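% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1 \NoRunningHeads

\topmatter
\title
Spectral multiplicities of flows, one value at a time
\endtitle
\abstract
Every non-empty set $E$ of positive integers is shown to be the set of spectral multiplicities of a weakly mixing probability preserving flow $T$, and of each transformation $T_t$ with $t\ne0$.
For sets containing $1$ or $2$ this is a theorem of Danilenko and Lema\'nczyk.
Our proof is a short Baire category argument which treats all sets alike: a generic skew product adds one prescribed multiplicity and no other.
\endabstract
\endtopmatter

\document

\head 0. Introduction
\endhead

Let $T=(T_t)_{t\in\Bbb R}$ be a measure preserving flow on a standard probability space $(X,\mu)$.
Its Koopman representation acts in $L^2(X)$ by
$$
U_T(t)f:=f\circ T_t.
$$
Restrict it to the subspace $L^2_0(X)$ of functions with zero mean.
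We write $\sigma_T$ for a measure of maximal spectral type of this restriction and $\Cal M(T)$ for the set of essential values of its multiplicity function.
The same notation is used for a single transformation.
The spectral multiplicity problem asks which sets $E\subset\Bbb N=\{1,2,\dots\}$ have the form $\Cal M(T)$ with $T$ ergodic, or weakly mixing.

For transformations, the known examples include all sets containing $1$ \cite{KwL}, all sets containing $2$ \cite{KaL}, \cite{Da2}, all singletons \cite{Ag}, the multiples of sets containing $1$ \cite{Da1}, and sets such as $\{p,q,pq\}$ \cite{Ry}.
The survey \cite{Da3} describes these constructions and records the general problem as open.
For flows, the singletons were obtained in \cite{DaS} and the sets such as $\{p,q,pq\}$ in \cite{So}.
Danilenko and Lema\'nczyk \cite{DaL, Theorem~0.1} proved the following statement under the assumption $E\cap\{1,2\}\ne\emptyset$.

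\proclaim{Theorem 0.1 (Main theorem)}
Let $E$ be a non-empty set of positive integers.
There is a weakly mixing probability preserving flow $T$ such that
\roster
\item"\rom{(i)}" $\Cal M(T)=E$, and
\item"\rom{(ii)}" $\Cal M(T_t)=E$ for every $t\ne0$.
\endroster
\endproclaim

Our purpose is to give a simple proof of their theorem.
The argument makes no use of their assumption on $E$, so we have left it out.
To our knowledge, the statement for arbitrary $E$ is new, for transformations as well as for flows.

Let us describe the proof.
In \cite{DaL}, the set $E$ is encoded in the orbits of a group automorphism by an algebraic lemma.
A rank-one flow and a cocycle satisfying a cohomological equation are then built by cutting and stacking, and the case $1\notin E$ calls for a second construction based on Cartesian squares.
None of these steps occurs here.
We add the elements of $E$ one at a time.
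Given a flow $T$ and a flow $S$ with $\Cal M(S)=\{m\}$, consider the skew product
$$
(x,y)\mapsto(T_tx,S_{\alpha(t,x)}y),
$$
where $\alpha$ is a real cocycle of $T$.
Its Koopman representation is the sum of $U_T$ and $m$ copies of a twisted representation $W^\alpha$.
For a suitable $T$ and a generic $\alpha$, we show that $W^\alpha$ has a simple spectrum, disjoint from that of $U_T$, {\it whatever the multiplicities of $T$ are}.
Thus $m$ is added to $\Cal M(T)$, and the step can be repeated.
Apart from basic measure theory, the tools are the spectral theorem, the Baire theorem and the Rokhlin lemma for flows.

Several ideas are borrowed.
The flows with $\Cal M(S)=\{m\}$ come from Ageev's generic argument \cite{Ag}, in the form given to it in \cite{DaS}.
Part (ii) is deduced from a weak limit, as in \cite{DaL, Proposition~4.3}, where the method is credited to Lema\'nczyk and Parreau.
Skew products of the above form are known as Rokhlin extensions; see \cite{LeP}.
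That twisting by a cocycle can lower the multiplicity was exploited for Cartesian squares in \cite{KaL}.
An induction over generic flows with homogeneous spectrum appears in \cite{So}, following \cite{Ry}; it uses direct products, and so it also creates all products of the chosen multiplicities.
The new ingredient is the extension step.

Section~1 collects the preliminaries.
Section~2 produces flows with homogeneous spectrum.
The extension step is carried out in Section~3, and Theorem~0.1 is deduced in Section~4.

\head 1. Preliminaries
\endhead

Probability spaces are standard and, unless stated otherwise, non-atomic.
Hence we may identify any two of them.
An action of a locally compact second countable group $G$ is a continuous homomorphism from $G$ to $\operatorname{Aut}(X,\mu)$ with the weak topology; we pass to a Borel point realization when needed.
The set $\Cal A_G$ of all actions is Polish in the topology of uniform convergence on compact sets.
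A basic neighborhood is given by a finite partition $\Cal P$ of $X$, a compact set $C\subset G$ and $\epsilon>0$: it prescribes up to $\epsilon$ the numbers $\mu(\gamma A\cap A')$, where $A,A'\in\Cal P$ and $\gamma\in C$.
Note that, for any probability space $Y$,
$$
\text{some isomorphism $X\times Y\to X$ takes $A\times Y$ onto $A$ for every $A\in\Cal P$.}\tag1-1
$$

By a {\it Kronecker flow} we mean an ergodic translation flow on a torus of dimension at least $2$.
It has a simple pure point spectrum, and its Koopman operators tend to $I$ along some sequence of times going to $+\infty$.
Kronecker flows and weakly mixing flows are free, so the following classical result applies to them.

\proclaim{Rokhlin lemma (see \cite{Li})}
Let $T$ be a free ergodic flow, $h>0$ and $0<\epsilon<1$.
There is a Borel set $B\subset X$ with a finite non-atomic measure $\nu$ such that the map $(s,x)\mapsto T_sx$ is one-to-one on $[0,h)\times B$ and sends $\text{\rom{Leb}}\times\nu$ to the restriction of $\mu$ to a set of measure $1-\epsilon$.
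\endproclaim

Let $F$ be a finite subset of a separable Hilbert space.
We call a unitary representation in this space {\it $(F,\epsilon,m)$-cyclic} if some $m$ vectors generate a closed invariant subspace lying at distance less than $\epsilon$ from each $f\in F$.
When $m=1$ we say {\it $(F,\epsilon)$-cyclic}.
The next lemma is standard; its second part goes back to Katok and Stepin.

\proclaim{Lemma 1.1}
Let $W_p$ be unitary representations of $\Bbb R^d$ in one separable Hilbert space, indexed by the points of a metric space.
Suppose that $p\mapsto W_p(t)$ is strongly continuous for each $t$.
\roster
\item"\rom{(i)}" The set of $p$ for which $W_p$ is $(F,\epsilon,m)$-cyclic is open.
\item"\rom{(ii)}" $W_p$ has multiplicity at most $m$ if and only if it is $(F,\epsilon,m)$-cyclic for all $F$ and $\epsilon$.
Countably many pairs $(F,\epsilon)$ suffice, so these $p$ form a $G_\delta$ set.
\item"\rom{(iii)}" If $N\subset\Bbb R^d$ is $\sigma$-compact, the set of $p$ for which the spectral measures of $W_p$ vanish on $N$ is $G_\delta$.
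\endroster
\endproclaim

\demo{Proof}
(i) A finite linear combination of vectors $W_p(t)e$ depends continuously on $p$.

(ii) If the multiplicity is at most $m$, then $m$ vectors generate the whole space.
Otherwise there are unit vectors $f_0,\dots,f_m$ with a common spectral measure and mutually orthogonal cyclic subspaces.
In the direct integral decomposition, the projection $\Pi$ onto an invariant subspace generated by $m$ vectors is a field of projections of rank at most $m$.
Hence $\sum_i\|\Pi f_i\|^2\le m$, that is, $\sum_i\|f_i-\Pi f_i\|^2\ge1$.
So the condition fails for $F=\{f_0,\dots,f_m\}$ and small $\epsilon$.
Finally, it is enough to take $\epsilon=1/k$ and $F$ inside a fixed countable dense set.

(iii) The spectral measure of a vector depends weakly continuously on $p$.
Its value on a compact set is therefore upper semicontinuous, and vanishes on a $G_\delta$ set of parameters.
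Intersect over countably many compact sets and a countable dense set of vectors.
\qed
\enddemo

A single weak limit will give both weak mixing and part (ii) of Theorem~0.1.
We say that a flow $T$ has {\it property} (W) if the operator
$$
P_T:=\int_0^1U_T(u)\,du
$$
belongs to the weak closure of $\{U_T(t)\mid t\in\Bbb R\}$.
Since $U_T(t)$ and $P_T$ depend continuously on $T$, this is a $G_\delta$ condition.
It clearly passes from $T$ to $T\times\text{Id}$.

\proclaim{Lemma 1.2}
Let $T$ be an ergodic flow with property \rom{(W)}.
Then $T$ is weakly mixing, $\sigma_T$ is singular, $\sigma_T\perp\sigma_T*\delta_s$ for all $s\ne0$, and $\Cal M(T_t)=\Cal M(T)$ for all $t\ne0$.
\endproclaim

\demo{Proof}
Let $U_T(t_n)\to P_T$ weakly.
Then, for every finite measure $\tau\ll\sigma_T$,
$$
e^{it_n\lambda}\to\varphi(\lambda):=\int_0^1e^{iu\lambda}\,du\quad\text{weakly in }L^2(\tau).
$$
The function $\varphi$ is analytic, $\varphi(0)=1$, and $|\varphi(\lambda)|<1$ for $\lambda\ne0$.
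So $\sigma_T$ has no atoms outside $0$, and by ergodicity it has none at $0$.
Thus $T$ is weakly mixing.

Suppose that $\tau\ne0$ and that both $\tau$ and $\tau*\delta_s$ are absolutely continuous with respect to $\sigma_T$.
Passing to a subsequence, assume that $e^{it_ns}\to c$.
Then $e^{it_n(\lambda+s)}$ converges weakly in $L^2(\tau)$ both to $\varphi(\lambda+s)$ and to $c\varphi(\lambda)$.
As $\tau$ is non-atomic, these two analytic functions agree on an uncountable set, hence everywhere.
At $\lambda=0$ we get $|\varphi(s)|=1$, so $s=0$.
Therefore $\sigma_T$ is singular to its non-trivial translates.
It has no absolutely continuous part, because such a part would overlap its small translates.

Given $t\ne0$, put $s=2\pi/t$.
Choose a set $A$ of full $\sigma_T$-measure with $\sigma_T(A+ks)=0$ for all integers $k\ne0$.
The map $\lambda\mapsto e^{it\lambda}$ is one-to-one on the set $A\setminus\bigcup_{k\ne0}(A+ks)$, which has full measure.
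Hence it carries the multiplicity function of $T$ to that of $T_t$.
\qed
\enddemo

\head 2. Flows with homogeneous spectrum
\endhead

In this section we prove the following version of the theorem of \cite{DaS} for flows.

\proclaim{Proposition 2.1}
Let $m\in\Bbb N$.
Let $\Cal C$ be an isomorphism invariant $G_\delta$ class of flows which contains $K\times\text{\rom{Id}}_{\Bbb Z/m\Bbb Z}$ for every Kronecker flow $K$.
Then $\Cal C$ contains an ergodic flow $T$ with property \rom{(W)} and $\Cal M(T)=\{m\}$.
\endproclaim

Let $\kappa$ be the cyclic shift of coordinates in $\Bbb R^m$.
Let $G:=\Bbb R^m\rtimes\Bbb Z/m\Bbb Z$ be generated by $\Bbb R^m$ and an element $J$ of order $m$ with $JvJ^{-1}=\kappa v$.
The diagonal $\{(t,\dots,t)\}$ is central in $G$.
The restriction of a $G$-action to it will be called the {\it diagonal flow}.

Put $\Phi_h:=\{vJ^j\mid v\in[0,h)^m,\ 0\le j<m\}$.
We say that a $G$-action {\it has towers} if the conclusion of the Rokhlin lemma holds for it, for all $h$ and $\epsilon$, with $\Phi_h$ and Haar measure in place of $[0,h)$ and Lebesgue measure.

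\proclaim{Lemma 2.2}
The conjugacy class of an action with towers is dense in $\Cal A_G$.
\endproclaim

\demo{Proof}
Suppose that $a$ and $a'$ have towers.
Take one tower for each, with the same $h$ and $\epsilon$, and a measure preserving isomorphism $\theta$ between the bases.
Extend the map $a_\phi x\mapsto a'_\phi\theta(x)$, $\phi\in\Phi_h$, $x\in B$, to an automorphism of $X$.
It intertwines $a_\gamma$ and $a'_\gamma$ at $a_\phi x$ whenever $\gamma\phi\in\Phi_h$.
Since $J\Phi_h=\Phi_h$, the exceptional set has measure at most $\epsilon+O(1/h)$, uniformly for $\gamma$ in a compact set.
So $a'$ is a limit of conjugates of $a$.

Now let $b$ be any action.
The product $a':=b\times a$ has towers, with bases $X\times B$.
By \thetag{1-1}, $b$ is a limit of isomorphic copies of $a'$.
\qed
\enddemo

We need two actions with towers.

\example{Example A}
Take linear flows $K^1,\dots,K^m$ on $\Bbb T^2$ whose $2m$ frequencies are rationally independent, and put $L_v:=K^1_{v_1}\times\cdots\times K^m_{v_m}$.
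Let $G$ act on $\Bbb T^{2m}\times\Bbb Z/m\Bbb Z$ by
$$
v(y,j):=(L_{\kappa^{-j}v}y,j),\qquad J(y,j):=(y,j+1).
$$
If $B_i$ is the base of a Rokhlin tower of height $h$ for $K^i$, then $B_1\times\cdots\times B_m\times\{0\}$ is the base of a $\Phi_h$-tower.
The diagonal flow is $K\times\text{Id}_{\Bbb Z/m\Bbb Z}$, where $K=K^1\times\cdots\times K^m$ is a Kronecker flow.
\endexample

\example{Example B}
Take a weakly mixing flow $R$ on $Y$.
Let $v$ act on $Y^m$ as $R_{v_1}\times\cdots\times R_{v_m}$, and let $J$ shift the coordinates cyclically.
If $B$ is the base of a Rokhlin tower of height $h$ for $R$, then $J$ generates an almost everywhere free action of $\Bbb Z/m\Bbb Z$ on $B^m$.
A fundamental domain for it is the base of a $\Phi_h$-tower.
\endexample

\demo{Proof of Proposition 2.1}
Consider the closed set
$$
Z:=\{\xi\in\Bbb R^m\mid\kappa^j\xi=\xi\text{ for some }0<j<m\}.
$$
We claim that a generic $G$-action, with diagonal flow $T$, has the following properties:
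\roster
\item"(a)" $T\in\Cal C$, and $U_T$ has multiplicity at most $m$ on the whole of $L^2(X)$;
\item"(b)" the spectral measures of the $\Bbb R^m$-action in $L^2_0(X)$ vanish on $Z$;
\item"(c)" $T$ has property (W).
\endroster
All three conditions are conjugacy invariant and $G_\delta$ (see Lemma~1.1).
Example~A satisfies (a).
Example~B satisfies (b).
Indeed, $L^2_0(Y^m)$ is spanned by tensors $f_1\otimes\cdots\otimes f_m$ in which some $f_i$ has zero mean.
The spectral measure of such a tensor is a product measure whose $i$-th factor is non-atomic, so it vanishes on $\bigcup_{j\ne i}\{\xi_j=\xi_i\}\supset Z$.
Thus (a) and (b) are generic by Lemma~2.2.

Condition (c) is a countable intersection of open conditions of the form
$$
\text{there is $t$ with }|\langle(U_T(t)-P_T)1_A,1_{A'}\rangle|<\epsilon\text{ for all }A,A'\in\Cal P,\tag2-1
$$
where $\Cal P$ is a finite partition.
So it suffices to satisfy \thetag{2-1} in a given neighborhood of an isomorphic copy $a$ of Example~A.
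Let $T$ be the diagonal flow of $a$.
Define an action $a^h$ on $X\times[0,1]$, with diagonal flow $T^h$, by
$$
a^h_v(x,u):=(a_{(1+u/h)v}x,u),\qquad a^h_J(x,u):=(a_Jx,u).
$$
Let $h\to+\infty$ along a sequence with $U_T(h)\to I$.
Then $a^h\to a\times\text{Id}$ and
$$
\langle U_{T^h}(h)1_{A\times[0,1]},1_{A'\times[0,1]}\rangle=\int_0^1\langle U_T(h+u)1_A,1_{A'}\rangle\,du\to\langle P_T1_A,1_{A'}\rangle.
$$
The corresponding matrix coefficient of $P_{T^h}$ has the same limit.
Transfer $a^h$ to $X$ by \thetag{1-1}, using a common refinement of $\Cal P$ and the partition defining the neighborhood.
For large $h$ we get an action in that neighborhood which satisfies \thetag{2-1} with $t=h$.
The claim is proved.

Take an action satisfying (a)--(c), and a Borel fundamental domain $\Delta$ for $\kappa$ in $\Bbb R^m\setminus Z$.
By (b), $L^2_0(X)$ is the orthogonal sum of the spectral subspaces of the $\Bbb R^m$-action corresponding to $\Delta,\kappa\Delta,\dots,\kappa^{m-1}\Delta$.
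These subspaces are $U_T$-invariant.
They are permuted cyclically by $J$, which commutes with $T$.
Hence the restriction of $U_T$ to $L^2_0(X)$ is the sum of $m$ copies of one representation $V$.
By (a), $V$ has a simple spectrum.
It has no non-zero invariant vector, since otherwise the $T$-invariant functions, constants included, would form a space of dimension greater than $m$.
So $T$ is ergodic and $\Cal M(T)=\{m\}$.
\qed
\enddemo

\head 3. Adding one multiplicity
\endhead

For each $m$, apply Proposition~2.1 to the class of all flows and fix the resulting flow $S^m$ on a space $Y$.
Its Koopman representation in $L^2_0(Y)$ is the sum of $m$ copies of a representation $V_m$ with a simple spectrum, acting in a space $H_m$.
By Lemma~1.2, the measure $\sigma_m:=\sigma_{S^m}$ is non-atomic, singular, and singular to its non-trivial translates.

Let $L^0(X)$ be the space of real measurable functions, with convergence in measure.
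A {\it cocycle} of a flow $T$ is a continuous map $\Bbb R\ni t\mapsto\alpha(t,\cdot)\in L^0(X)$ such that $\alpha(t+s,x)=\alpha(s,x)+\alpha(t,T_sx)$ almost everywhere, for all $s,t$.
A function $b\in L^0(X)$ and a bounded real Borel function $g$ give the cocycles
$$
\partial b(t,x):=b(T_tx)-b(x),\qquad\alpha_g(t,x):=\int_0^tg(T_sx)\,ds.
$$
Let $\Cal Z(T)$ be the closure of the group of {\it coboundaries} $\partial b$ under uniform convergence on compact sets of times.
It is a Polish group of cocycles.
If $T$ is free and ergodic, then $\Cal Z(T)$ contains every $\alpha_g$.
Indeed, put $b(T_sx):=\alpha_g(s,x)$ for $(s,x)\in[0,h)\times B$ in a Rokhlin tower, and $b:=0$ elsewhere.
Then $\partial b(t,\cdot)=\alpha_g(t,\cdot)$ outside a set of measure at most $\epsilon+|t|/h$.

Given $m$ and a cocycle $\alpha$, define a flow on $X\times Y$ and a unitary representation in $L^2(X,H_m)$ by
$$
T^\alpha_t(x,y):=(T_tx,S^m_{\alpha(t,x)}y),\qquad(W_m^\alpha(t)f)(x):=V_m(\alpha(t,x))f(T_tx).
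$$
Both depend continuously on $\alpha$.
For fixed $g$ and $t$, the operator $W_m^{\alpha_g}(t)$ also depends strongly continuously on $T$.
The decomposition $L^2(X\times Y)=L^2(X)\oplus L^2(X,L^2_0(Y))$ gives
$$
U_{T^\alpha}\cong U_T\oplus\underbrace{W_m^\alpha\oplus\cdots\oplus W_m^\alpha}_{m\text{ times}}.\tag3-1
$$
Moreover,
$$
W_m^{\alpha+\partial b}(t)=M_b^{-1}W_m^\alpha(t)M_b,\quad\text{where }(M_bf)(x):=V_m(b(x))f(x).\tag3-2
$$
For a constant function $c$ we have $W_m^{\alpha_c}(t)=U_T(t)\otimes V_m(ct)$.

\proclaim{Lemma 3.1}
Let $U$ be a unitary representation of $\Bbb R$ in a separable space, and let $N\subset\Bbb R$ be a Borel set of zero Lebesgue measure.
For almost every $c$, the spectral measures of $t\mapsto U(t)\otimes V_m(ct)$ vanish on $N$.
\endproclaim

\demo{Proof}
Let $\rho$ be a measure of maximal spectral type of $U$.
The maximal spectral type in question is the image of $\rho\times\sigma_m$ under $(\lambda,\theta)\mapsto\lambda+c\theta$.
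For $\theta\ne0$, the set $\{c\mid\lambda+c\theta\in N\}$ is null.
Since $\sigma_m(\{0\})=0$, the Fubini theorem completes the proof.
\qed
\enddemo

We now single out the property which drives the induction.

\definition{Definition 3.2}
A flow $T$ is {\it flexible} if for every $m$, every finite set $F\subset L^2(X,H_m)$ and every $\epsilon>0$ there is a function $g$ with $\sup|g|<\epsilon$ such that $W_m^{\alpha_g}$ is $(F,\epsilon)$-cyclic.
We call $T$ {\it good} if both $T$ and $T\times\text{Id}_{[0,1]}$ are flexible.
\enddefinition

For fixed $m,F,\epsilon$, the condition on $T$ is a union, over $g$, of conditions which are open by Lemma~1.1(i).
Countably many triples $m,F,\epsilon$ suffice, and the map $T\mapsto T\times\text{Id}_{[0,1]}$ is continuous.
So the good flows form an isomorphism invariant $G_\delta$ class.
If $T$ is good then so is $T\times\text{Id}_{[0,1]}$, because $[0,1]^2$ is isomorphic to $[0,1]$.

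\proclaim{Lemma 3.3}
Let $K$ be a Kronecker flow and $\Omega$ a probability space, possibly with atoms.
Then $K\times\text{\rom{Id}}_\Omega$ is flexible, and hence good.
\endproclaim

\demo{Proof}
Fix $m,F,\epsilon$.
By approximation, we may assume that the elements of $F$, as functions of $\omega\in\Omega$, are constant on the cells of a finite partition $\Omega_1,\dots,\Omega_n$.
Put $g(x,\omega):=c_i$ for $\omega\in\Omega_i$, where the $c_i\in(0,\epsilon)$ are to be chosen.
The functions which are constant in $\omega$ on every cell form an invariant subspace containing $F$.
On this subspace,
$$
W_m^{\alpha_g}(t)\cong\bigoplus_{i=1}^nU_K(t)\otimes V_m(c_it).
$$
The $i$-th summand is itself the sum of the representations $e^{\sqrt{-1}\lambda t}V_m(c_it)$ over the eigenvalues $\lambda$ of $K$.
Their spectral types are distinct translates of one dilate of $\sigma_m$, so they are singular and pairwise mutually singular.
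Thus the $i$-th summand has a simple singular spectrum.
Using Lemma~3.1, choose $c_1,\dots,c_n$ in turn so that each summand is spectrally disjoint from the preceding ones.
Then the whole subspace is cyclic.

The same applies with $\Omega\times[0,1]$ in place of $\Omega$, so the flow is good.
\qed
\enddemo

\proclaim{Proposition 3.4}
Let $T$ be a good ergodic flow with property \rom{(W)}, and let $m\in\Bbb N$.
For a generic $\alpha\in\Cal Z(T)$,
\roster
\item"\rom{(i)}" $T^\alpha$ is good and has property \rom{(W)},
\item"\rom{(ii)}" $W_m^\alpha$ is spectrally disjoint from $U_T$, and
\item"\rom{(iii)}" $W_m^\alpha$ has a simple spectrum.
\endroster
Consequently $T^\alpha$ is ergodic and $\Cal M(T^\alpha)=\Cal M(T)\cup\{m\}$.
\endproclaim

\demo{Proof}
By Lemma~1.2, $T$ is weakly mixing, so $\Cal Z(T)$ contains all the $\alpha_g$.

(i) This is a $G_\delta$ condition on $\alpha$.
It holds on the dense set of coboundaries, because the map $(x,y)\mapsto(x,S^m_{b(x)}y)$ conjugates $T\times\text{Id}_Y$ to $T^{\partial b}$.

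(ii) By Lemma~1.2, there is a $\sigma$-compact Lebesgue null set $N\ni0$ which carries $\sigma_T$.
The cocycles $\alpha$ for which the spectral measures of $W_m^\alpha$ vanish on $N$ form a $G_\delta$ set, by Lemma~1.1(iii).
This set contains some $\alpha_c$ by Lemma~3.1.
By \thetag{3-2} it contains all the cocycles $\alpha_c+\partial b$, which are dense.

(iii) By Lemma~1.1, it suffices to show that each open set
$$
O(F,\epsilon):=\{\alpha\in\Cal Z(T)\mid W_m^\alpha\text{ is $(F,\epsilon)$-cyclic}\}
$$
is dense.
Fix $b\in L^0(X)$.
As $T$ is flexible, there are functions $g_n$ with $\sup|g_n|\to0$ and $\alpha_{g_n}\in O(M_bF,\epsilon)$.
By \thetag{3-2}, the cocycles $\alpha_{g_n}+\partial b$ lie in $O(F,\epsilon)$, and they converge to $\partial b$.
So the closure of $O(F,\epsilon)$ contains all coboundaries, and is therefore the whole of $\Cal Z(T)$.

The last assertion follows from \thetag{3-1}.
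Here $W_m^\alpha$ has no non-zero invariant vector because $0\in N$.
\qed
\enddemo

\head 4. Realization of arbitrary sets as spectral multiplicities
\endhead

\demo{Proof of Theorem 0.1}
Write $E=\{m_1,m_2,\dots\}$.
By Lemma~3.3, Proposition~2.1 applies to the class of good flows.
It gives a good ergodic flow $T^{(1)}$ with property (W) and $\Cal M(T^{(1)})=\{m_1\}$.
Applying Proposition~3.4 with $m=m_2,m_3,\dots$ in turn, we obtain a chain of extensions
$$
T^{(1)}\leftarrow T^{(2)}\leftarrow T^{(3)}\leftarrow\cdots
$$
of good ergodic flows with property (W), acting on spaces $X_1,X_2,\dots$.
Let $T$ be the last of them if $E$ is finite, and their inverse limit otherwise.

The Koopman representation of $T$ in $L^2_0$ is the orthogonal sum of its parts in
$$
L^2_0(X_1),\quad L^2(X_2)\ominus L^2(X_1),\quad L^2(X_3)\ominus L^2(X_2),\quad\dots
$$
These parts are pairwise spectrally disjoint and contain no non-zero invariant vectors.
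The $k$-th one has homogeneous multiplicity $m_k$.
Hence $T$ is ergodic and $\Cal M(T)=E$.

Property (W) can be tested on finitely many vectors at a time from the dense subspace $\bigcup_kL^2(X_k)$.
Any such vectors lie in a single $L^2(X_k)$, and $T^{(k)}$ has property (W).
So $T$ has it too.
By Lemma~1.2, $T$ is weakly mixing and $\Cal M(T_t)=E$ for every $t\ne0$.
\qed
\enddemo

\Refs
\widestnumber\key{KwL}

\ref\key Ag \by O. N. Ageev
\paper The homogeneous spectrum problem in ergodic theory
\jour Invent. Math. \vol 160 \yr 2005 \pages 417--446
\endref

\ref\key Da1 \by A. I. Danilenko
\paper Explicit solution of Rokhlin's problem on homogeneous spectrum and applications
\jour Ergodic Theory Dynam. Systems \vol 26 \yr 2006 \pages 1467--1490
\endref

\ref\key Da2 \bysame
\paper On new spectral multiplicities for ergodic maps
\jour Studia Math. \vol 197 \yr 2010 \pages 57--68
\endref

\ref\key Da3 \bysame
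\paper A survey on spectral multiplicities of ergodic actions
\finalinfo arXiv:1104.1961
\endref

\ref\key DaL \by A. I. Danilenko and M. Lema\'nczyk
\paper Spectral multiplicities for ergodic flows
\finalinfo arXiv:1008.4845
\endref

\ref\key DaS \by A. I. Danilenko and A. V. Solomko
\paper Ergodic Abelian actions with homogeneous spectrum
\finalinfo arXiv:1001.2259
\endref

\ref\key KaL \by A. Katok and M. Lema\'nczyk
\paper Some new cases of realization of spectral multiplicity function for ergodic transformations
\jour Fund. Math. \vol 206 \yr 2009 \pages 185--215
\endref

\ref\key KwL \by J. Kwiatkowski (Jr.) and M. Lema\'nczyk
\paper On the multiplicity function of ergodic group extensions. II
\jour Studia Math. \vol 116 \yr 1995 \pages 207--215
\endref

\ref\key LeP \by M. Lema\'nczyk and F. Parreau
\paper Lifting mixing properties by Rokhlin cocycles
\finalinfo arXiv:1102.0848
\endref

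\ref\key Li \by D. A. Lind
\paper Locally compact measure preserving flows
\jour Advances in Math. \vol 15 \yr 1975 \pages 175--193
\endref

\ref\key Ry \by V. V. Ryzhikov
\paper Spectral multiplicities and asymptotic operator properties of actions with invariant measure
\jour Sb. Math. \vol 200 \yr 2009 \pages 1833--1845
\endref

\ref\key So \by A. V. Solomko
\paper New spectral multiplicities for ergodic actions
\jour Studia Math. \vol 208 \yr 2012 \pages 229--247
\endref

\endRefs
\enddocument
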